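\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title[Closed geodesics and sharp spectral multipliers]{Closed geodesics, Bochner--Riesz means and sharp spectral multipliers on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be the Laplace--Beltrami operator on a closed manifold of dimension $n\ge2$, and let $\alpha=|1/p-1/2|$. Sogge found the critical index of Bochner--Riesz summability on $L^p$ for $\alpha\ge1/(n+1)$. We treat the remaining exponents. The Riesz means of order $\delta\ge0$ are uniformly bounded on $L^p$ for every closed $n$-manifold if and only if
$$\delta>n\alpha-\tfrac12\qquad\text{and}\qquad\delta\ge\tfrac{n-1}{2}\,\alpha .$$
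The second condition has no Euclidean counterpart. It is necessary on every hyperbolic manifold, on every surface of negative Euler characteristic, for an open dense set of metrics on any surface, and on every $3$-manifold with curvature in $[-4,-1]$. On these surfaces the means are bounded on $L^4$ exactly when $\delta\ge1/8$, so the Carleson--Sj\"olin theorem fails there. We also find the sharp order of smoothness in the H\"ormander multiplier theorem on these manifolds, and we show that the same obstruction occurs for the Dirichlet Laplacian on a generic convex planar domain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed Riemannian manifold of dimension $n\ge2$ and let $L\ge0$ be its Laplace--Beltrami operator. The spectral theorem assigns to each bounded function $F$ on $[0,\infty)$ a bounded operator $F(\sqrt L)$ on $L^2(X)$. The multiplier problem asks how much smoothness of $F$ makes this operator bounded on $L^p(X)$. Its model case is the family of Bochner--Riesz means
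$$S_R^\delta=(1-L/R^2)_+^\delta,\qquad R>0,\quad\delta\ge0 .$$
For $1\le p<\infty$, the convergence $S_R^\delta f\to f$ in $L^p$ for all $f\in L^p$ is equivalent to
\begin{equation}\label{BR}
\sup_{R>0}\|S_R^\delta\|_{p\to p}<\infty .
\end{equation}
For general multipliers one fixes a non-zero $\eta\in C_c^\infty(0,\infty)$ and asks whether
\begin{equation}\label{Hor}
\|F(\sqrt L)\|_{p\to p}\le C\Big(\sup_{t>0}\|\eta F(t\,\cdot)\|_{W^q_s}+\|F\|_\infty\Big)
\end{equation}
for all bounded $F$ that are continuous on $(0,\infty)$. Here $W_s^q$ is the $L^q$ Sobolev space of order $s$. Throughout the paper
$$\alpha=\Big|\frac1p-\frac12\Big| .$$

Our starting point is the work of Duong, Sikora and Yan \cite{DSY}, which builds on \cite{DOS}. They derive weighted multiplier theorems of order $s>n/2$ from Gaussian heat kernel bounds and Plancherel estimates, with $q=2$ on compact manifolds. They also point out that finding the best $q$ is essentially the problem of sharp Bochner--Riesz summability. The condition $s>n/2$ serves all $1<p<\infty$ at once. We are concerned with the sharp conditions for a given $p$.

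On $\R^n$, the Bochner--Riesz conjecture states that for $p\ne2$ the bound \eqref{BR} holds exactly when
\begin{equation}\label{Euc}
\delta>\max\{n\alpha-\tfrac12,\ 0\}.
\end{equation}
For $n=2$ this is the theorem of Carleson and Sj\"olin \cite{CS}, and a proof for $n=3$ is given in the recent preprint \cite{OA}. Euclidean results transfer to flat tori, and \eqref{Euc} is also the correct condition on the round sphere $S^2$ \cite{So1}. On an arbitrary closed manifold, Sogge \cite{So2} proved in 1987 that \eqref{Euc} is correct in the Stein--Tomas range $\alpha\ge1/(n+1)$. Seeger and Sogge \cite{SeS} obtained the corresponding form of \eqref{Hor}, and abstract versions of both results are in \cite{COSY}.

As far as we know, the range $0<\alpha<1/(n+1)$ has remained open on general manifolds, even for surfaces. What is well understood there is the local part of $S^\delta_R$, which comes from the wave group at short times. It obeys the Euclidean bounds for all $p$ when $n=2$ \cite{Ho}, and beyond the Stein--Tomas range when $n\ge3$ \cite{Le,GHI}. Local counterexamples exist only for $n\ge3$ \cite{MS}. They rely on variable curvature (compare \cite{DGGZ}) and do not reach the Stein--Tomas exponent.

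We show that the global problem has a different answer. For $0<\alpha<1/(n+1)$, the bound \eqref{BR} holds on every closed manifold when
\begin{equation}\label{new}
\delta\ge\frac{n-1}{2}\,\alpha,
\end{equation}
and a single closed geodesic can make this condition necessary. On a surface any hyperbolic closed geodesic does so. This solves the Bochner--Riesz problem, endpoints included, for generic closed surfaces and for closed hyperbolic manifolds of every dimension.

The reason is as follows. A wave of frequency $\lambda$ and bounded amplitude that travels along the stable manifold of a hyperbolic closed geodesic contracts exponentially. After a time $t\approx\log\lambda$ it lies in a tube of radius about $\lambda^{-1/2}$, so for $p>2$ its $L^p$ norm has grown by about $\lambda^{(n-1)\alpha/2}$. Its spectrum lies essentially in a window of unit length. On such a window $e^{-it\sqrt L}$ is an average of Riesz means with total weight about $\lambda^\delta t^{\delta+1}$. Comparing the powers of $\lambda$ gives \eqref{new}.

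The behaviour of waves near a hyperbolic orbit on logarithmic time scales is familiar in semiclassical analysis; see \cite{CP,CR,EN}. We borrow two devices from that field. One is the iteration of a truncated propagator, as in \cite{NZ}. The other is the quantization of defining functions of the stable and unstable manifolds, as in \cite{Dy}. We have not seen this phenomenon applied to the multiplier problem on closed manifolds. An extra necessary condition of a different origin was found for Hermite expansions by Lee and Ryu \cite{LR}.

Section 2 collects the geometric and analytic tools. The main results are stated in Section 3. Section 4 proves the necessary conditions, and Section 5 completes the two sharp theorems. Section 6 applies them to surfaces, to manifolds of higher dimension and to Euclidean domains.

\section{Hyperbolic orbits and semiclassical calculus}

Let $X$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$. We allow a smooth boundary, in which case $L$ carries the Dirichlet condition. We write $X^\circ$ for the interior and $\pi:T^*X\to X$ for the projection. Norms without a subscript are $L^2$ norms or matrix norms. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of the frequency parameters.

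Let $\Phi_t$ be the unit speed geodesic flow, with specular reflection at the boundary, extended homogeneously to $T^*X\setminus0$. A \emph{closed geodesic} is a periodic orbit $\gamma\subset S^*X$ whose reflections, if any, are transversal. It is \emph{hyperbolic} if its linear Poincar\'e map has no eigenvalue of modulus one. The eigenvalues come in reciprocal pairs. Let $e^{\mu_{\min}}$ and $e^{\mu_{\max}}$ be the least and the greatest of the moduli that exceed one, and set
\begin{equation}\label{theta}
\theta(\gamma)=\frac{\mu_{\min}}{\mu_{\min}+\mu_{\max}}\in\Big(0,\frac12\Big],\qquad \theta(X)=\sup_\gamma\theta(\gamma).
\end{equation}
The supremum is over hyperbolic closed geodesics, and is $0$ if there are none. When $n=2$, every hyperbolic closed geodesic has $\theta(\gamma)=1/2$.

\begin{lemma}\label{coord}
Let $\gamma$ be a hyperbolic closed geodesic of length $\ell$. There are a point $z_0\in\gamma$ over $X^\circ$ and smooth coordinates $(\tau,\zeta_-,\zeta_+)\in\R\times\R^{n-1}\times\R^n$ on $T^*X$, centred at $z_0$, with the following properties.

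{\rm(i)} The set $\{\zeta_-=0,\ \zeta_+=0\}$ is an arc of $\gamma$.

{\rm(ii)} The set $\{\zeta_+=0\}$ is the graph of $d\phi$, where $\phi$ is smooth and $|d\phi|=1$.

{\rm(iii)} Let $0<\epsilon<\mu_{\min}$, let $m$ be a sufficiently large integer and put $\kappa=\Phi_{m\ell}$. In a neighbourhood of $z_0$ there are smooth matrices $A_\pm$ such that $\zeta_\pm\circ\kappa=A_\pm\zeta_\pm$ and
$$\|A_+\|<\Lambda_+:=e^{m(\mu_{\max}+\epsilon)},\qquad\|A_-\|<\Lambda_-:=e^{-m(\mu_{\min}-\epsilon)} .$$
Moreover $\tau\circ\kappa=\tau$ on $\{\zeta_+=0\}$.
\end{lemma}

\begin{proof}
Along an interior arc of $\gamma$, the stable vectors correspond to a Lagrangian family of normal Jacobi fields. The times at which a non-zero member of such a family vanishes are isolated. We choose $z_0$ away from those times.

By the stable manifold theorem, $z_0$ has smooth local strong stable and unstable manifolds $W^{ss},W^{uu}\subset S^*X$ of dimension $n-1$. Their germs are invariant under $\Phi_\ell$. Let $W^s$ and $W^u$ be the unions of $\Phi_\tau W^{ss}$ and of $\Phi_\tau W^{uu}$ over small $\tau$. They meet transversally in $S^*X$ along $\gamma$.

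Let $\zeta_-$ and $\zeta_+'$ be $\R^{n-1}$-valued defining functions in $S^*X$ of $W^u$ and $W^s$, respectively. Extend the parameter $\tau$ smoothly from $W^s$ to $S^*X$. Extend all three functions homogeneously of degree zero, and put $\zeta_+=(\zeta_+',|\xi|-1)$. The differentials are independent at $z_0$, and (i) holds.

The flow preserves the symplectic form and contracts the tangent vectors of $W^{ss}$. Hence $W^s=\{\zeta_+=0\}$ is Lagrangian. By the choice of $z_0$, the map $\pi|_{W^s}$ is a local diffeomorphism. This proves (ii).

The germs of $\{\zeta_\pm=0\}$ are invariant under $\kappa$, so Taylor's formula gives the matrices $A_\pm$. The matrix $A_\pm(z_0)$ is the $m$-th power of the map induced by $d\Phi_\ell$ on the normal space of $\{\zeta_\pm=0\}$. These two maps have spectral radii $e^{\mu_{\max}}$ and $e^{-\mu_{\min}}$. The norm bounds therefore hold at $z_0$ for large $m$, and then near $z_0$. The last assertion follows from $\kappa\Phi_\tau W^{ss}\subset\Phi_\tau W^{ss}$.
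\end{proof}

\noindent{\bf Semiclassical calculus.}
Fix a quantization $\Op=\Op_h$ of symbols in $C_c^\infty(T^*X^\circ)$, which may be vector or matrix valued. All our symbols are independent of $h$. We use the standard facts \cite{Zw}
\begin{equation}\label{calc}
\Op(b)\Op(c)=\Op(bc)+O(h),\qquad\|\Op(b)\|\le\sup\|b\|+Ch^{1/2},
\end{equation}
where the first also holds if $b$ is a smooth function on $X$ acting by multiplication. For $a\in C_c^\infty(X^\circ)$ and real smooth $\phi$ we have
\begin{equation}\label{wkb}
\Op(b)(ae^{i\phi/h})=b(x,d\phi(x))\,ae^{i\phi/h}+O_{L^2}(h).
\end{equation}

We also use Egorov's theorem at a fixed time $T$. Suppose that the trajectory of $z_0$ on $[0,T]$ begins and ends over $X^\circ$ and has only transversal reflections. If $\chi$ is supported close enough to $z_0$, then
\begin{equation}\label{egorov}
\Op(b)\,e^{-iT\sqrt L}\Op(\chi)=e^{-iT\sqrt L}\Op\big((b\circ\Phi_T)\chi\big)+O_{L^2\to L^2}(h).
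\end{equation}
Indeed, up to a negligible error, $e^{-iT\sqrt L}\Op(\chi)$ is a Fourier integral operator associated with $\Phi_T$. See \cite{Zw} for closed manifolds, and \cite{Ch} and \cite[Appendix A]{DZ} for transversal reflections.

\medskip
\noindent{\bf Known multiplier estimates.}
We shall combine our results with the following theorem.

\begin{theorem}\label{known}
Let $X$ be closed and let $1\le p\le\infty$.

{\rm(a)} {\rm\cite{So3}} If $p\ge2$ and $\alpha\le1/(n+1)$, then
$$\|\mathbf 1_{[k,k+1)}(\sqrt L)\|_{2\to p}\lesssim(1+k)^{(n-1)\alpha/2},\qquad k\ge0 .$$

{\rm(b)} {\rm\cite{So2}} If $\alpha\ge1/(n+1)$ and $\delta>n\alpha-1/2$, then \eqref{BR} holds.

{\rm(c)} {\rm\cite{SeS}} If $1<p<\infty$, $\alpha\ge1/(n+1)$ and $s>n\alpha$, then \eqref{Hor} holds with $q=2$.

{\rm(d)} {\rm\cite{KST}} If $F$ is continuous and compactly supported, then
$$\|F(\sqrt{-\Delta})\|_{L^p(\R^n)\to L^p(\R^n)}\le\sup_{R>0}\|F(\sqrt L/R)\|_{p\to p}.$$
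\end{theorem}

\section{Sharp spectral multiplier theorems on compact manifolds}

The next three theorems are the main results. The hypothesis $\theta(X)=1/2$ is verified in Section 6 for all the classes of closed manifolds named in the abstract.

\begin{theorem}\label{main}
Let $X$ be a closed manifold of dimension $n\ge2$, let $1\le p\le\infty$ and let $\delta\ge0$. If
\begin{equation}\label{range}
\delta>n\alpha-\frac12\qquad\text{and}\qquad\delta\ge\frac{n-1}2\,\alpha,
\end{equation}
then the means $S_R^\delta$ are uniformly bounded on $L^p(X)$. If $\theta(X)=1/2$, then \eqref{range} is also necessary.
\end{theorem}

\begin{theorem}\label{mult}
Let $X$ be a closed manifold of dimension $n\ge2$. Let $1<p<\infty$, $p\ne2$ and $2\le q\le\infty$, and put
$$s(p,q)=\max\Big\{n\alpha,\ \frac{n-1}2\,\alpha+\frac1q\Big\}.$$
Then \eqref{Hor} holds for $s>s(p,q)$. If $\theta(X)=1/2$, then \eqref{Hor} fails for $s<s(p,q)$.
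\end{theorem}

The new necessary conditions come from the following result, in which $X$ may have a boundary.

\begin{theorem}\label{lower}
Suppose that $X$ has a hyperbolic closed geodesic. Let $1\le p\le\infty$, $p\ne2$, and put $\sigma=(n-1)\theta(X)\alpha$.

{\rm(a)} If \eqref{BR} holds, then $\delta\ge\sigma$.

{\rm(b)} If \eqref{Hor} holds for some $1\le q\le\infty$ and $s\ge0$, then $s\ge\sigma+1/q$.

{\rm(c)} If $p<2$ and $0\le\delta<\sigma$, there is $f\in L^p(X)$ such that
$$\limsup_{R\to\infty}|S_R^\delta f(x)|=\infty$$
on a set of positive measure.
\end{theorem}

\noindent{\bf Remarks.}

1) Every closed manifold carries a metric with $\theta(X)=1/2$, by Proposition \ref{pert}. Thus \eqref{range} is exactly the range that is valid for all metrics. Gaussian bounds, the Plancherel condition of \cite[Theorem 3.3]{DSY} and the spectral cluster condition of \cite{COSY} hold on all closed manifolds. Consequently no theorem based on those hypotheses alone can go beyond \eqref{range} or below $s(p,q)$.

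2) With strict inequalities, the sufficiency statements follow from Theorem \ref{known} by interpolation. What is new is that these interpolated bounds are optimal, and that equality is allowed in \eqref{new}. On $\R^n$, by contrast, the means at the index in \eqref{Euc} are unbounded for every $p\ne2$.

3) We do not determine the critical index when $\theta(X)<1/2$ or when $X$ has a boundary. We also leave open the case $s=s(p,q)$ of Theorem \ref{mult}.

\section{Proof of Theorem \ref{lower}}

We first show that a wave of bounded amplitude can concentrate in a thin tube within logarithmic time.

\begin{prop}\label{focus}
Let $\gamma$ be a hyperbolic closed geodesic and let $0<\vartheta<\theta(\gamma)$. There are $a\in C_c^\infty(X^\circ)$ with $\|a\|=1$ and a real smooth $\phi$ with $|d\phi|=1$ near $\supp a$ such that $u_\lambda=ae^{i\lambda\phi}$ has the following property. For large $\lambda$ there are $t_\lambda\in[0,C\log\lambda]$ and $E_\lambda\subset X$ with
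$$|E_\lambda|\le C\lambda^{-(n-1)\vartheta},\qquad\lim_{\lambda\to\infty}\big\|e^{-it_\lambda\sqrt L}u_\lambda\big\|_{L^2(X\setminus E_\lambda)}=0 .$$
\end{prop}

\begin{proof}
Put $h=1/\lambda$. Choose $\epsilon>0$ such that
$$\vartheta<\vartheta':=\frac{\mu_{\min}-\epsilon}{\mu_{\min}+\mu_{\max}} .$$
Apply Lemma \ref{coord} with $m$ so large that $\Lambda_-\le1/4$ and $\Lambda_+\ge4$. Let $U=e^{-im\ell\sqrt L}$.

\smallskip
\emph{Step 1: the truncated evolution.}
Write $Q_r=\{|\tau|,|\zeta_-|,|\zeta_+|\le r\}$. Fix $r$ so small that Lemma \ref{coord}(iii) and \eqref{egorov}, with $T=m\ell$, apply on $Q_{3r}$. We may also assume that there is an $\R^{n-1}$-valued submersion $y$, defined near $\pi(Q_{3r})$, which vanishes on the projection of the arc in Lemma \ref{coord}(i).

Choose smooth functions $\chi,\chi_1,\psi$ with values in $[0,1]$ such that
\begin{itemize}
\item $\chi=1$ on $Q_r$ and $\supp\chi\subset Q_{2r}$;
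\item $\chi_1=1$ on $Q_{2r}$ and $\chi_1$ is supported in the interior of $Q_{3r}$;
\item $\psi$ depends only on $\tau$, vanishes for $|\tau|\le r/4$ and equals $1$ for $|\tau|\ge r/2$.
\end{itemize}
We regard $\zeta_\pm$ and $\psi$ as compactly supported symbols by cutting them off away from $Q_{3r}\cup\kappa(Q_{3r})$.

Take $\phi$ from Lemma \ref{coord}(ii). Choose $a$ of norm one such that $(x,d\phi(x))\in Q_{r/4}$ for $x\in\supp a$, and define
$$w_0=u_\lambda,\qquad v_k=\Op(\chi)w_k,\qquad w_{k+1}=Uv_k .$$
We consider only
$$0\le k\le K:=\Big\lfloor\frac{\log\lambda}{m(\mu_{\min}+\mu_{\max})}\Big\rfloor .$$
For small $h$, \eqref{calc} gives $\|w_k\|\le(1+Ch^{1/2})^K\le2$. All errors below are fixed operators of norm $O(h)$ applied to $w_k$, so they are uniform in $k$.

\smallskip
\emph{Step 2: three recursive inequalities.}
Suppose that $b\circ\kappa=\sum_iM_ib_i$ on $Q_{3r}$, where $b,b_i$ are symbols and the $M_i$ are smooth matrices. By \eqref{calc} and \eqref{egorov},
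\begin{align*}
\Op(b)v_{k+1}&=\Op(b\chi)\,U\Op(\chi)w_k+O(h)\\
&=U\Op\big(((b\chi)\circ\kappa)\,\chi\big)w_k+O(h)\\
&=U\sum_i\Op\big(\chi_1(\chi\circ\kappa)M_i\big)\Op(b_i)v_k+O(h).
\end{align*}
Since $U$ is unitary,
\begin{equation}\label{step}
\|\Op(b)v_{k+1}\|\le\sum_i\Big(\sup_{Q_{3r}}\|M_i\|+Ch^{1/2}\Big)\|\Op(b_i)v_k\|+Ch .
\end{equation}

We apply this to $\zeta_\pm\circ\kappa=A_\pm\zeta_\pm$ and to $\psi\circ\kappa=\psi+c\cdot\zeta_+$. The last identity holds with a smooth $c$ because $\psi\circ\kappa-\psi$ vanishes on $\{\zeta_+=0\}$. With $N_k^\pm=\|\Op(\zeta_\pm)v_k\|$ and $N_k^0=\|\Op(\psi)v_k\|$ we obtain, for small $h$,
$$N^\pm_{k+1}\le\Lambda_\pm N_k^\pm+Ch,\qquad N_{k+1}^0\le2N_k^0+CN_k^++Ch .$$
Both $\zeta_+$ and $\psi$ vanish on the graph of $d\phi$ over $\supp a$. Hence \eqref{wkb} gives $N_0^++N_0^0\lesssim h$. Also $N_0^-\lesssim1$. As $\Lambda_+\ge4$ and $\Lambda_-\le1/4$, it follows that
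\begin{equation}\label{moments}
N_k^++N_k^0\lesssim h\Lambda_+^k,\qquad N_k^-\lesssim\Lambda_-^k+h .
\end{equation}
The choice of $K$ balances these two bounds:
\begin{equation}\label{balance}
h\Lambda_+^K\le\Lambda_-^K\lesssim h^{\vartheta'} .
\end{equation}

\smallskip
\emph{Step 3: the truncation loses little.}
Suppose that $z\in Q_{3r}$ satisfies $\zeta_+(z)=0$ and $\psi(z)=0$. Then $|\tau|<r/2$ and $\kappa(z)=(\tau,A_-\zeta_-,0)$ with $|A_-\zeta_-|\le3r/4$. So $\kappa(z)$ is an interior point of $Q_r$, and $1-\chi\circ\kappa$ vanishes near $z$. We may therefore divide by $|\zeta_+|^2+\psi^2$ and write
$$\chi_1(1-\chi\circ\kappa)=c_1\cdot\zeta_++c_2\psi$$
with smooth compactly supported $c_1,c_2$. By \eqref{egorov}, \eqref{calc} and \eqref{moments},
\begin{align*}
\|Uv_k-v_{k+1}\|&=\big\|\Op\big((1-\chi\circ\kappa)\chi\big)w_k\big\|+O(h)\\
&\lesssim N_k^++N_k^0+h\lesssim h\Lambda_+^k .
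\end{align*}
Also $v_0=u_\lambda+O(h)$ by \eqref{wkb}. Summing over $k$ and using \eqref{balance}, we get
\begin{equation}\label{close}
\|U^Ku_\lambda-v_K\|\lesssim h^{\vartheta'} .
\end{equation}

\smallskip
\emph{Step 4: concentration.}
Let $\omega$ be a smooth cut-off, compactly supported in the domain of $y$ and equal to $1$ on $\pi(Q_{3r})$. The function $y\circ\pi$ vanishes on $\{\zeta_-=0,\ \zeta_+=0\}$. On $Q_{3r}$ it is therefore a combination of $\zeta_-$ and $\zeta_+$ with smooth coefficients. By \eqref{calc}, \eqref{moments} and \eqref{balance},
$$\|\omega y\,v_K\|\lesssim N_K^++N_K^-+h\lesssim h^{\vartheta'},\qquad\|(1-\omega)v_K\|\lesssim h .$$
The set $E_\lambda=\{x\in\supp\omega:|y(x)|\le h^\vartheta\}$ has measure $O(h^{(n-1)\vartheta})$, and
$$\|v_K\|_{L^2(X\setminus E_\lambda)}\le\|(1-\omega)v_K\|+h^{-\vartheta}\|\omega y\,v_K\|\lesssim h^{\vartheta'-\vartheta}.$$
Together with \eqref{close}, this proves the proposition with $t_\lambda=Km\ell$.
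\end{proof}

Fix $\beta\in C_c^\infty(-2,2)$ with $0\le\beta\le1$ and $\beta=1$ on $[-1,1]$. Our test multipliers are
$$G_\lambda(\xi)=e^{it_\lambda\xi}\,\beta\Big(\frac{\xi-\lambda}{\log\lambda}\Big).$$

\begin{lemma}\label{cost}
Let $\delta,s\ge0$ and $1\le q\le\infty$. For large $\lambda$,
\begin{equation}\label{sob}
\sup_{t>0}\|\eta\,G_\lambda(t\,\cdot)\|_{W_s^q}\lesssim\lambda^{s-1/q}(\log\lambda)^C,
\end{equation}
and there is a complex measure $\nu_\lambda$ on $(0,\infty)$ such that
\begin{equation}\label{sub}
G_\lambda(\sqrt L)=\int_0^\infty S_R^\delta\,d\nu_\lambda(R),\qquad\int_0^\infty d|\nu_\lambda|\lesssim\lambda^\delta(\log\lambda)^C .
\end{equation}
\end{lemma}

\begin{proof}
The function $\eta\,G_\lambda(t\,\cdot)$ vanishes unless $t\approx\lambda$. In that case its support has length $O(\lambda^{-1}\log\lambda)$ and its $j$-th derivative is $O((\lambda\log\lambda)^j)$. This gives \eqref{sob} for even integers $s$, and the general case follows by interpolation.

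For \eqref{sub}, put $H(v)=G_\lambda(\sqrt{\lambda^2+\lambda v})$ for $v>-\lambda$, and $H(v)=0$ otherwise. Then $H$ is supported in $|v|\le5\log\lambda$ and $|H^{(j)}|\lesssim(\log\lambda)^j$. Let $H_\delta$ be its Weyl fractional derivative of order $\delta+1$. It vanishes to the right of $\supp H$ and satisfies
$$H(v_0)=\frac1{\Gamma(\delta+1)}\int_\R(v-v_0)_+^\delta H_\delta(v)\,dv,\qquad\|H_\delta\|_1\lesssim\sum_{j\le\delta+2}\|H^{(j)}\|_1 .$$
Substitute $v_0=(L-\lambda^2)/\lambda$. Only $v>-\lambda$ contributes, and with $R^2=\lambda^2+\lambda v$ we have
$$\Big(v-\frac{L-\lambda^2}\lambda\Big)_+^\delta=\Big(\frac{R^2}{\lambda}\Big)^\delta S_R^\delta .$$
Since $R^2\le2\lambda^2$ on the support of $H_\delta$, we obtain \eqref{sub}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
By duality we may assume that $p<2$. Let $0<\vartheta<\theta(X)$ and apply Proposition \ref{focus} to a closed geodesic with $\theta(\gamma)>\vartheta$. Since $|d\phi|=1$, we have $\|(L-\lambda^2)u_\lambda\|\lesssim\lambda$, and hence $\|(\sqrt L-\lambda)u_\lambda\|\lesssim1$. It follows that
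$$\beta\Big(\frac{\sqrt L-\lambda}{\log\lambda}\Big)u_\lambda=u_\lambda+o_{L^2}(1).$$
Put $f_\lambda=\mathbf 1_{E_\lambda}e^{-it_\lambda\sqrt L}u_\lambda$. H\"older's inequality and Proposition \ref{focus} give
\begin{equation}\label{test}
\|f_\lambda\|_p\le|E_\lambda|^\alpha\lesssim\lambda^{-(n-1)\vartheta\alpha},\qquad G_\lambda(\sqrt L)f_\lambda=u_\lambda+o_{L^2}(1).
\end{equation}
As $X$ has finite measure and $|u_\lambda|=|a|$, we have $\|G_\lambda(\sqrt L)f_\lambda\|_p\to\|a\|_p$. Therefore
$$\|G_\lambda(\sqrt L)\|_{p\to p}\gtrsim\lambda^{(n-1)\vartheta\alpha}.$$
If \eqref{BR} holds, then \eqref{sub} forces $\delta\ge(n-1)\vartheta\alpha$. If \eqref{Hor} holds, then \eqref{sob} and $\|G_\lambda\|_\infty=1$ force $s-1/q\ge(n-1)\vartheta\alpha$. Letting $\vartheta\to\theta(X)$ proves (a) and (b).

For (c), choose $\vartheta$ and $\delta'$ with $\delta<\delta'<(n-1)\vartheta\alpha$. By \eqref{test}, the functions $g_\lambda=\lambda^{\delta'}f_\lambda$ tend to $0$ in $L^p$. By \eqref{sub}, for large $\lambda$,
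$$\sup_{R>0}|S_R^\delta g_\lambda|\ge|G_\lambda(\sqrt L)f_\lambda| ,$$
and the right side tends to $|a|$ in $L^2$. So the maximal operator is not continuous at $0$ from $L^p$ to the topology of convergence in measure. By Banach's principle, there is $f\in L^p$ with $\sup_R|S_R^\delta f|=\infty$ on a set of positive measure. For $R$ in a bounded interval only finitely many eigenfunctions occur, so (c) follows.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{mult}}

In this section $X$ is closed. For the endpoint in \eqref{new} we need the following theorem on oscillatory integrals. It is due to H\"ormander \cite{Ho} for $n=2$ and to Lee \cite{Le} for $n\ge3$; see also \cite{GHI}.

Let $\varphi(x,w)$ be a real smooth phase and $b(x,w)$ a smooth compactly supported amplitude on $\R^n\times\R^{n-1}$. Suppose that on $\supp b$ the maps $w\mapsto\nabla_x\varphi(x,w)$ are immersions whose images have definite second fundamental form. Then for $N\ge1$, $\epsilon>0$ and $p\ge2(n+2)/n$,
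\begin{equation}\label{osc}
\Big\|\int e^{iN\varphi(\cdot,w)}b(\cdot,w)g(w)\,dw\Big\|_{L^p(\R^n)}\le C_\epsilon N^{-n/p+\epsilon}\|g\|_{L^p(\R^{n-1})}.
\end{equation}
The constant is stable under small smooth perturbations of $\varphi$ and $b$.

\begin{prop}\label{endpoint}
If $0<\alpha<1/(n+1)$ and $\delta\ge(n-1)\alpha/2$, then \eqref{BR} holds.
\end{prop}

\begin{proof}
We may assume that $p>2$ and that $R$ is large. We use the usual separation of short and long times, as in \cite{So2,So4}. Away from the origin, the Fourier transform of $(1-\xi^2)_+^\delta$ has the form $e^{-it}c(t)+e^{it}c(-t)$, where $c$ is a symbol of order $-1-\delta$. An even dyadic partition of unity in $t$ gives
$$S_R^\delta=\rho_0(\sqrt L/R)+\sum_{j\ge1}2^{-j\delta}T_j,$$
where
$$T_j=\rho_j\big(r_j(\sqrt L-R)\big)+\rho_j\big(-r_j(\sqrt L+R)\big),\qquad r_j=2^j/R .$$
Here $\rho_0$ is an even Schwartz function, and the $\hat\rho_j$ with $j\ge1$ form a bounded family of smooth functions supported in $\{1/2\le|t|\le2\}$. The first term is uniformly bounded on $L^p$, for instance by \cite{DOS}. Fix $r_*>0$ much smaller than the injectivity radius.

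\smallskip
\emph{Long times, $r_j>r_*$.}
For $\xi\ge0$ the multiplier of $T_j$ is $O((1+|\xi-R|)^{-M})$ for every $M$, uniformly in $j$. Theorem \ref{known}(a) and the inclusion $L^p\subset L^2$ give $\|T_j\|_{p\to p}\lesssim R^{(n-1)\alpha/2}$. Hence
$$\sum_{r_j>r_*}2^{-j\delta}\|T_j\|_{p\to p}\lesssim R^{-\delta+(n-1)\alpha/2}\le1 .$$

\smallskip
\emph{Short times, $r_j\le r_*$.}
The operator $T_j$ is an average of $\cos(t\sqrt L)$ over $r_j/2\le|t|\le2r_j$. By finite propagation speed it suffices to estimate it on functions supported in a ball of radius $r_j$. Dilate normal coordinates around that ball by $1/r_j$. The rescaled metrics form a bounded family in $C^\infty$ and are close to the Euclidean metric. Let $d$ be the rescaled distance. The wave parametrix and stationary phase, as in \cite[Lemma 5.1.3]{So4}, show that the rescaled kernel is
$$2^{j(n-1)/2}\sum_\pm e^{\pm i2^jd(x,x')}b_\pm(x,x')+O(1).$$
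The amplitudes are uniformly bounded in $C^\infty$ and supported where $d(x,x')\approx1$.

Split the amplitudes into finitely many pieces of small support. On each piece freeze one coordinate of $x'$ whose level sets are transversal to the geodesics from $x$. As the other coordinates vary, $\nabla_xd(x,x')$ parametrizes an open part of the ellipsoid $S_x^*X$. Thus \eqref{osc} applies. After integrating in the frozen variable we obtain
$$\|T_j\|_{p\to p}\le C_\epsilon2^{j(n\alpha-1/2+\epsilon)}\qquad\text{if }\alpha\ge\frac1{n+2}.$$
Interpolating the case $\alpha=1/(n+2)$ with $\|T_j\|_{2\to2}\lesssim1$ gives
$$\|T_j\|_{p\to p}\le C_\epsilon2^{j((n-2)\alpha/2+\epsilon)}\qquad\text{if }\alpha\le\frac1{n+2}.$$
For $0<\alpha<1/(n+1)$, both $n\alpha-1/2$ and $(n-2)\alpha/2$ are strictly less than $(n-1)\alpha/2\le\delta$. So the sum of $2^{-j\delta}\|T_j\|_{p\to p}$ over $r_j\le r_*$ is bounded uniformly in $R$.
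\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $p=2$ is trivial. For $p\ne2$, sufficiency follows from Theorem \ref{known}(b) and Proposition \ref{endpoint}.

Conversely, suppose that $\theta(X)=1/2$ and that \eqref{BR} holds. Theorem \ref{lower}(a) gives $\delta\ge(n-1)\alpha/2>0$. By Theorem \ref{known}(d), the Euclidean Bochner--Riesz operator of order $\delta$ is bounded on $L^p(\R^n)$. Herz's necessary condition \cite{He} then gives $\delta>n\alpha-1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
We begin with sufficiency. If $\alpha\ge1/(n+1)$, then $s(p,q)=n\alpha$ and we use Theorem \ref{known}(c). Otherwise put $\varrho=(n+1)\alpha\in(0,1)$.

Suppose first that $1/q>\varrho/2$, and define $q_0\in[2,\infty)$ by $1/q=\varrho/2+(1-\varrho)/q_0$. Let $p_1$ lie on the same side of $2$ as $p$ and satisfy $|1/p_1-1/2|=1/(n+1)$. For a fixed $\tilde\eta\in C_c^\infty(0,\infty)$ and finite sequences $(F_j)$, consider the bilinear map
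$$\big((F_j),f\big)\mapsto\sum_j(\tilde\eta F_j)(2^{-j}\sqrt L)f .$$
It is bounded from $\ell^\infty(W^2_{s_1})\times L^{p_1}$ to $L^{p_1}$ for $s_1>n/(n+1)$, by Theorem \ref{known}(c). It is bounded from $\ell^\infty(W^{q_0}_{s_0})\times L^2$ to $L^2$ for $s_0>1/q_0$, by Sobolev embedding. Neither bound depends on the length of the sequence. By complex interpolation it is bounded from $\ell^\infty(W^q_s)\times L^p$ to $L^p$ for
$$s>\frac{\varrho n}{n+1}+\frac{1-\varrho}{q_0}=\frac{n-1}2\,\alpha+\frac1q=s(p,q).$$
Apply this to the dyadic pieces of $F$ and pass to the limit. The value $F(0)$ contributes only a multiple of the projection onto constants. This proves \eqref{Hor}.

If $1/q\le\varrho/2$, then $s(p,q)=n\alpha$. In this case we use the result just proved for an exponent $\tilde q<q$ with $1/\tilde q$ slightly larger than $\varrho/2$.

For necessity, suppose that $\theta(X)=1/2$ and that \eqref{Hor} holds. Theorem \ref{lower}(b) gives $s\ge(n-1)\alpha/2+1/q$. Next take $F(\xi)=\eta(\xi)e^{iN\xi^2}$. For all dilates of $F$ the right side of \eqref{Hor} is $O(N^s)$. By stationary phase, $F(\sqrt{-\Delta})$ has norm at least $cN^{n\alpha}$ on $L^p(\R^n)$. Theorem \ref{known}(d) now gives $s\ge n\alpha$.
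\end{proof}

\section{Applications}

\subsection{Compact surfaces}

\begin{prop}\label{surf}
Suppose that a closed surface $X$ has a hyperbolic closed geodesic. Then \eqref{BR} holds if and only if
$$\delta>2\alpha-\tfrac12\qquad\text{and}\qquad\delta\ge\tfrac12\alpha .$$
The hypothesis holds for every metric if $X$ has negative Euler characteristic. On any closed surface it holds for a set of metrics that is open and dense in the $C^\infty$ topology.
\end{prop}

\begin{proof}
Since $n=2$, we have $\theta(X)=1/2$ and Theorem \ref{main} applies. The other two assertions are known facts from dynamics, and we recall why they hold.

If the Euler characteristic is negative, the geodesic flow has positive topological entropy \cite{Di}. It then has a hyperbolic periodic orbit by Katok's theorem \cite{Ka}; see \cite{LS} for the case of flows.

Hyperbolic orbits persist under perturbation, which gives openness. For density, start from any metric and any closed geodesic. By \cite{KT}, a small perturbation makes it either hyperbolic or elliptic of non-resonant twist type. In the second case we perturb again, using the bumpy metric theorem \cite{An}, so that all closed geodesics and their iterates are non-degenerate.

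Moser's twist theorem now gives an annulus invariant under the return map $P$, whose boundary curves have distinct irrational rotation numbers. By the Poincar\'e--Birkhoff theorem, some iterate $P^k$ has a fixed point in this annulus. The indices of the fixed points are $\pm1$ and add up to zero, so one of them is $-1$. At that point $2-\operatorname{tr}dP^k=\det(I-dP^k)<0$, and the orbit is hyperbolic.
\end{proof}

The flow need not be chaotic. The standard torus of revolution in $\R^3$ has an integrable geodesic flow. Its inner equator lies in the region of negative curvature and is therefore hyperbolic. So on this torus, too, \eqref{BR} holds on $L^4$ exactly when $\delta\ge1/8$.

\subsection{Manifolds of negative curvature}

\begin{prop}\label{neg}
Let $X$ be closed, with sectional curvatures in $[-b^2,-1]$. Then $\theta(X)\ge1/(1+b)$. Moreover $\theta(X)=1/2$ if $b=1$, or if $n=3$ and $b\le2$. In these two cases Theorems \ref{main} and \ref{mult} are sharp on $X$.
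\end{prop}

\begin{proof}
Along a geodesic, the unstable Jacobi fields are the solutions of $J'=VJ$. Here $V$ is the shape operator of the unstable horosphere. It depends continuously on the unit tangent vector and satisfies $1\le V\le b$. In a parallel frame it solves $V'+V^2+\mathcal R=0$, where $\mathcal R$ is the curvature matrix. Let $B(t_0,t_1)$ be the solution operator of $J'=VJ$ from time $t_0$ to time $t_1\ge t_0$. Then
\begin{equation}\label{jac}
\|B(t_0,t_1)\|\le e^{b(t_1-t_0)},\qquad\|B(t_0,t_1)^{-1}\|\le e^{-(t_1-t_0)} .
\end{equation}
A closed geodesic of length $\ell$ therefore has $\ell\le\mu_{\min}\le\mu_{\max}\le b\ell$. This proves the first assertion and the case $b=1$.

Now let $n=3$ and $b\le2$. Fix $x\in X$ and a large $T$. There is a unit vector at $x$ along whose geodesic $B(0,T)$ is conformal. Otherwise the direction of greatest expansion would define a continuous line field on the sphere $S_xX$.

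By the specification property \cite{Bo}, this geodesic segment is shadowed by a closed geodesic $\tilde\gamma$ of length between $T$ and $T+C$. We mark the objects belonging to $\tilde\gamma$ with a tilde. Since the curvature is at most $-1$, after a bounded shift of time the two unit tangent vectors at time $t\in[0,T]$ are at distance $O(e(t))$, where $e(t)=e^{-t}+e^{-(T-t)}$. Parallel frames matched at time $T/2$ stay $O(e(t))$ apart. Hence $\mathcal R-\tilde{\mathcal R}=O(e(t))$.

The difference $D=V-\tilde V$ satisfies $D'=-VD-D\tilde V+O(e(t))$. Because $V,\tilde V\ge1$,
$$\|D(t)\|\lesssim e^{-2t}+\int_0^te^{-2(t-t')}e(t')\,dt'\lesssim e(t).$$
By \eqref{jac}, the derivative of $\tilde B(t,T)B(t,T)^{-1}$ on $[T/2,T]$ is
$$O\big(e^{(b-1)(T-t)}e(t)\big)=O(1).$$
Likewise the derivative of $B(0,t)^{-1}\tilde B(0,t)$ on $[0,T/2]$ is $O(1)$. The same bounds hold for the inverses. Thus
$$\tilde B(0,T)=H_1B(0,T)H_2,\qquad\|H_i^{\pm1}\|\lesssim T .$$
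So the return map of $\tilde\gamma$ on its unstable space has condition number $O(T^4)$. It follows that $\mu_{\max}-\mu_{\min}=O(\log T)$, while $\mu_{\min}\ge T$. Letting $T\to\infty$ gives $\theta(X)=1/2$.
\end{proof}

\subsection{Perturbations and generic metrics}

\begin{prop}\label{pert}
Let $n\ge2$.

{\rm(a)} The standard flat metric on $\mathbb T^n$ is a $C^\infty$ limit of real analytic metrics with $\theta=1/2$. Every closed $n$-manifold carries a smooth metric with $\theta=1/2$.

{\rm(b)} On every closed $n$-manifold, the smooth metrics with $\theta>0$ contain a set that is open and dense in the $C^2$ topology. For each such metric and each $p\ne2$, the bound \eqref{BR} fails for all small $\delta>0$.
\end{prop}

\begin{proof}
On $(\R/2\pi\mathbb Z)^n$ consider the metric
$$dx_1^2+\dots+dx_{n-1}^2+\Big(1+\epsilon\sum_{i<n}\sin^2x_i\Big)dx_n^2,\qquad\epsilon>0 .$$
The circle $x_1=\dots=x_{n-1}=0$ is a closed geodesic with Jacobi equation $J''=\epsilon J$. Hence $\mu_{\min}=\mu_{\max}=2\pi\sqrt\epsilon$. Every $n$-manifold contains an embedded copy of $S^1\times B^{n-1}$. We place a tube around this geodesic there and extend the metric arbitrarily. This proves (a).

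Contreras \cite{Co} proved that for a $C^2$ open and dense set of smooth metrics the geodesic flow has a non-trivial hyperbolic basic set. Such a set contains hyperbolic periodic orbits, so (b) follows from Theorem \ref{lower}(a).
\end{proof}

\subsection{Dirichlet Laplacians on Euclidean domains}

The obstruction also occurs for the flat Laplacian.

\begin{prop}
Let $L$ be the Dirichlet Laplacian on a bounded smooth domain $\Omega\subset\R^2$ that has a hyperbolic periodic billiard orbit with transversal reflections. Then \eqref{BR} requires $\delta\ge\alpha/2$. For $p<2$ and $\delta<\alpha/2$, the means of some $f\in L^p(\Omega)$ diverge on a set of positive measure. The hypothesis holds for every ellipse other than a disc, and for a $C^\infty$ open and dense set of convex domains with positively curved boundary.
\end{prop}

\begin{proof}
The first two assertions follow from Theorem \ref{lower} with $n=2$ and $\theta=1/2$.

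Let $\Omega$ be convex with positively curved boundary. A diameter of $\Omega$, of length $d$, is an orbit with two reflections. Let $k_1,k_2$ be the curvatures at its ends and put $g_i=dk_i-1$. Multiplying the matrices of free flight and reflection shows that the Poincar\'e map has trace $4g_1g_2-2$. So the orbit is hyperbolic if $g_1g_2>1$. For an ellipse with semi-axes $a>b$ we have $g_1=g_2=2a^2/b^2-1>1$.

In general, the second variation of chord length at its maximum gives $g_1,g_2>0$ and $g_1g_2\ge1$. An arbitrarily small perturbation that keeps the end points and their tangents fixed and increases $k_1$ makes the inequality strict. This proves density. Openness follows from the persistence of hyperbolic orbits.
\end{proof}

For smooth planar domains, the cluster estimates of Smith and Sogge \cite{SmS}, combined with \cite{COSY} and interpolation, give \eqref{BR} when $\delta>\max\{2\alpha-1/2,\,2\alpha/3\}$. The critical index on $L^4$ of a non-circular ellipse therefore lies between $1/8$ and $1/6$.

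\end{document}
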